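\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tD}{\widetilde{\Delta}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{quest*}{Question}

\begin{document}

\title{On The Maximal Rank Property for Stable Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(C \subset \pp^r\) be a general Brill--Noether curve, with \(r \geq 3\). The maximal rank theorem says that \(C\) imposes the expected number of conditions on sections of line bundles. The syzygies of \(C\) are governed by the same question for bundles of differential forms.

We answer this question for every slope-stable bundle \(E\) on \(\pp^r\), in any characteristic: apart from finitely many degrees and genera, all the maps \(H^0(E(k)) \to H^0(E(k)|_C)\) have maximal rank. In particular, in each \(\pp^r\), the ideal of \(C\) has the expected minimal free resolution with finitely many exceptions.
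\end{abstract}

\maketitle

\section{Introduction}

Let \(C \subset \pp^r\) be a curve of degree \(d\) and genus \(g\), general both in moduli and in its embedding. Its Hilbert function records the conditions it imposes on sections of \(\oo(k)\), and its graded Betti numbers record the conditions it imposes on sections of \(\Omega^i(k)\). Both are instances of one problem.

\begin{quest*}
For which vector bundles \(E\) on \(\pp^r\) is the restriction map
\begin{equation} \label{res}
H^0(E(k)) \to H^0(E(k)|_C)
\end{equation}
of maximal rank (injective or surjective) for every \(k\)?
\end{quest*}

For \(E = \oo\) this is the maximal rank conjecture. After work of Hirschowitz \cite{hi}, Ballico and Ellia \cite{be}, and others, it was proven in characteristic zero by Larson \cite{mrc}. An input to that proof is the generality of the quadric section of a space curve, which Larson studied in positive characteristic in \cite{source}.

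Much less is known in higher rank. Id\`a \cite{ida} determined the generators of the ideal of a general union of lines in \(\pp^3\). The preprint \cite{ballico} treats \(\Omega^1\) and \(\Omega^2\) for nonspecial space curves of large degree. Hirschowitz and Simpson \cite{hs} treated all the \(\Omega^i\) with the curve replaced by a large set of general points. We give an answer for all stable bundles in all dimensions, throughout the Brill--Noether range. The ground field is algebraically closed, of any characteristic.

\begin{defi}
Fix \(r \geq 3\), and put \(\rho(d, g) = (r + 1)d - rg - r(r + 1)\). When \(\rho(d, g) \geq 0\), a unique component of \(\overline{M}_g(\pp^r, d)\) dominates \(\overline{M}_g\) and has as its general member a nondegenerate map from a smooth curve. This general member is an embedding with \(H^1(T_{\pp^r}|_C) = 0\); see \cite[\S1]{lv} and \cite[\S2]{vogt}. The points of this component are called \emph{BN-curves}.
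\end{defi}

\begin{thm} \label{thm:main}
Let \(E\) be a slope-stable vector bundle on \(\pp^r\), with \(r \geq 3\). For all but finitely many \((d, g)\) with \(\rho(d, g) \geq 0\), and \(C\) a general BN-curve of degree \(d\) and genus \(g\), the map \eqref{res} has maximal rank for every integer \(k\).
\end{thm}

The hypothesis is nearly necessary: if \(E\) is not slope-semistable, there are infinitely many exceptions (Proposition~\ref{prop:converse}). Taking \(E = \Omega^i\) determines the minimal free resolution.

\begin{thm} \label{thm:res}
Fix \(r \geq 3\), and let \(\mathsf{S}\) be the homogeneous coordinate ring of \(\pp^r\). Let \(k \geq 2\) be minimal with \(\binom{k + r}{r} > kd + 1 - g\), and put
\[\chi_i = \binom{k + i - 1}{i}\binom{k + r}{r - i} - \binom{r}{i}(kd + 1 - g) + \binom{r - 1}{i - 1} d.\]
For all but finitely many \((d, g)\) with \(\rho(d, g) \geq 0\), the ideal of a general BN-curve of degree \(d\) and genus \(g\) has minimal free resolution \(0 \to \mathsf{F}_{r - 1} \to \cdots \to \mathsf{F}_0\), where
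\[\mathsf{F}_i = \mathsf{S}(-k - i)^{\max(\chi_i, 0)} \oplus \mathsf{S}(-k - i - 1)^{\max(-\chi_{i + 1}, 0)}.\]
\end{thm}

Exceptions do occur. A general rational quintic in \(\pp^3\) has \(k = 3\) and \(\chi_1 > 0\), but it has a \(4\)-secant line and so is not cut out by cubics. Linearly normal curves give infinitely many exceptions if \(r\) is allowed to vary \cite{epsw}. Our argument is asymptotic and does not produce a list of the exceptions.

We use the Horace method, specializing part of \(C\) into a hypersurface. Hyperplanes and quadrics are unsuitable, because \(E\) may become unstable on them. We use instead a general projection \(S\) of a scroll of large degree, whose double locus forces stability to persist. The cost is that the rest of the curve meets \(S\) in points which are far from general. Section~\ref{sec:clusters} develops tools for such points. Sections~\ref{sec:scroll}--\ref{sec:trace} prove a maximal rank theorem on \(S\). Sections~\ref{sec:bn} and~\ref{sec:deg} apply it repeatedly, trading the curve for general points, as Alexander and Hirschowitz \cite{ah} did for fat points. Section~\ref{sec:res} deduces Theorem~\ref{thm:res}.

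\subsection*{Notation}
We write \(s = r - 2\). The stable bundle \(E\) has rank \(q\) and slope \(\mu\); after a twist, \(-1 < \mu \leq 0\). We fix an embedding of \(E\) as a subbundle of a sum of copies of \(\oo(c)\), so that sections of \(E\) have \emph{coordinates}. Except in Section~\ref{sec:scroll}, the symbols \(O\) and \(o\) and the word ``bounded'' refer to \(k \to \infty\).

\section{Interpolation Along Clusters \label{sec:clusters}}

Let \(X\) be a smooth variety and \(\E\) a vector bundle of rank \(q\) on \(X\). All spaces of sections below are finite-dimensional.

A \emph{family of clusters} is a smooth irreducible variety \(T\) with smooth morphisms \(p_1, \ldots, p_u \colon T \to X\), such that the points of each \emph{cluster} \(\{p_1(t), \ldots, p_u(t)\}\) are distinct. It is \emph{mobile} if any two or three of the \(p_i\) define a smooth morphism to \(X^2\) or \(X^3\). Put \(U = qu\). For \(V \subset H^0(\E)\), let \(w(V) \leq U\) be the number of conditions that a general cluster imposes on \(V\).

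\subsection{Stationarity}
For \(N_0 \geq 1\), we call \(V\) \emph{\(N_0\)-stable} if every nonzero \(V' \subset V\) with \(w(V') < U\) satisfies \(\dim V' < N_0 \cdot w(V')\). This property passes to subspaces. The next lemma is a form of the stationarity argument of \AA dlandsvik and Nenashev; see Blomenhofer and Casarotti \cite{bc}.

\begin{lm} \label{lm:stat}
Let \(V\) be \(N_0\)-stable and \(N \geq N_0\). Then either \(N\) general clusters impose \(UN\) conditions on \(V\), or no nonzero section in \(V\) vanishes on \(N + U\) general clusters.
\end{lm}
\begin{proof}
Let \(K_i \subset V\) consist of the sections vanishing on general clusters \(t_1, \ldots, t_i\). The numbers \(w(K_i) \in [0, U]\) are nonincreasing, so \(w(K_{i - 1}) = w(K_i)\) for some \(i\) with \(N \leq i \leq N + U\). The restriction of \(K_i\) to a general cluster \(t\) is therefore unchanged when any one of \(t_1, \ldots, t_i\) is omitted. Thus it is a subspace \(W(t)\) depending only on \(t\).

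Let \(V' \subset V\) consist of the sections whose restriction to a general cluster \(t\) lies in \(W(t)\). For \(j \leq i\) we have \(K_i \subset K_j \cap V' \subset V'\), so \(w(K_j \cap V') = w(V')\). Hence
\[0 \leq \dim K_i = \dim V' - i \cdot w(V').\]
By \(N_0\)-stability, either \(w(V') = U\) or \(V' = 0\). These give the two alternatives.
\end{proof}

\subsection{Overloading a Line}
Lemma~\ref{lm:stat} leaves a bounded error. We remove it by placing slightly too many points on a line and moving them off to first order. This is in the spirit of the differential Horace method of \cite{ah, hs}.

Let \(L \simeq \pp^1\) be a curve in \(X\) with globally generated normal bundle \(N_L\). Let \(\Gamma \subset L\) be a finite set with \(H^0(\E|_L(-\Gamma)) = 0\), and put
\[\Lambda = H^1(\E|_L(-\Gamma))^\vee = H^0(\E^\vee \otimes K_L(\Gamma)), \qquad h = \dim \Lambda.\]
A section \(f\) vanishing on \(L\) has a derivative \(df \in H^0(\E \otimes N_L^\vee)\), which can be paired with any \(\lambda \in \Lambda\).

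\begin{prop} \label{prop:line}
Let \(V \subset H^0(\E)\), let \(Z \subset X \smallsetminus L\) be a finite set, and let \(V^0 \subset V\) consist of the sections vanishing on \(L \cup Z\). Write \(\dim V^0 = UN + h + \chi\), and suppose \(h + \chi > U^2\) and \(N_0 := N - h - U \geq 1\). Assume that:
\begin{enumerate}
\item[(a)] \(V^0\) is \(N_0\)-stable;
\item[(b)] for every nonzero \(\lambda \in \Lambda\), the space \(V^\lambda = \{f \in V^0 : \lambda(df) = 0\}\) has dimension less than \(UN_0\).
\end{enumerate}
Fix \(N\) general clusters, and move \(\Gamma \cup Z\) in any one-parameter family in which the points of \(\Gamma\) have general normal velocities. Then the sections in \(V\) vanishing on the clusters and on a general member of this family form a space of dimension at most \(\max(\chi, 0)\).
\end{prop}
\begin{proof}
Let \(K \subset V^0\) consist of the sections vanishing on the clusters. Since \(\dim V^0 > U(N + U)\), Lemma~\ref{lm:stat} gives \(\dim K = h + \chi\).

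We claim that \(K \cap V^\lambda = 0\) for \emph{all} nonzero \(\lambda\). Otherwise the closed subset of \(\pp\Lambda \times T^N\) where this fails dominates \(T^N\). Some fiber over \(\pp\Lambda\) then has a component of codimension at most \(h - 1\) in \(T^N\). Project this component to \(T, T^2, \ldots, T^N\) in turn. The dimension increases by \(\dim T\) at all but at most \(h - 1\) steps, and the component dominates the product of the factors where it does. So, for one fixed \(\lambda\), a nonzero section in \(V^\lambda\) vanishes on \(N - h = N_0 + U\) general clusters. This contradicts (b) and Lemma~\ref{lm:stat}.

A choice of normal vectors \(v = (v_p)_{p \in \Gamma}\) defines a linear map
\[A_v \colon K \to \E|_\Gamma \to H^1(\E|_L(-\Gamma)), \qquad f \mapsto [(df(v_p))_p].\]
Choose \(v\) so that the rank of \(A_v\) is largest. Suppose there are nonzero \(f \in \ker A_v\) and \(\lambda \in (\operatorname{im} A_v)^\perp\). Then \(\lambda(A_{v'} f) = 0\) for all \(v'\), since otherwise \(A_v + tA_{v'}\) would have larger rank for general \(t\). This pairing is a sum of residues at \(\Gamma\). So \(\lambda(df)\) has no poles, and lies in \(H^0(N_L^\vee \otimes K_L) = 0\). This contradicts the claim. Hence \(A_v\) is injective or surjective, and \(\dim \ker A_v = \max(\chi, 0)\).

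Finally, let \(f_0 + t f_1 + \cdots\) be a family of sections vanishing on the clusters and on the moving points. Then \(f_0\) vanishes on \(\Gamma\), hence on \(L\), so \(f_0 \in K\). Moreover \(df_0(v_p) = -f_1(p)\) for \(p \in \Gamma\), so \(A_v f_0 = 0\). The limit of the spaces in question is thus contained in \(\ker A_v\).
\end{proof}

\subsection{Two Lemmas in Rank One}

\begin{lm} \label{lm:scalar}
Fix a smooth projective variety \(X\), a very ample class \(H\), and an integer \(u\). Let \(T\) be a family of clusters of size \(u\) for which all the maps \((p_i, p_j)\), \(i \neq j\), are smooth. If a general cluster imposes fewer than \(u\) conditions on \(W \subset H^0(kH)\), then \(\dim W = O((\log k)^u)\), uniformly in \(T\).
\end{lm}
\begin{proof}
There is a nontrivial relation \(\sum \lambda_i \cdot p_i^* f = 0\) valid for all \(f \in W\), with \(\lambda_i\) rational on \(T\). Discard the indices with \(\lambda_i = 0\), and choose \(t\) where the other \(\lambda_i\) are regular and nonzero. Filter \(W\) by the minimum order of vanishing at the \(p_i(t)\); this order is \(O(k)\). The leading terms of a section are forms \(f_i\) of a common degree on the tangent spaces at the \(p_i(t)\), and
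\begin{equation} \label{leading}
\textstyle\sum_i \lambda_i(t) \cdot f_i \circ dp_i = 0.
\end{equation}

Define the \emph{weight} of a monomial to be its degree in characteristic zero, and the sum of the base-\(p\) digits of all its exponents in characteristic \(p\). Up to a nonzero scalar, the coefficient in \(f_i\) of a monomial of weight \(e\) is extracted by a product of \(e\) directional Hasse derivatives, each of order \(1\) or a power of \(p\). Suppose \(e \geq u\). For \(j \neq i\), the kernel of \(dp_j\) surjects under \(dp_i\) onto the tangent space. So we may lift these \(e\) directions to \(T\) in such a way that each \(\ker dp_j\) with \(j \neq i\) contains one of them. The lifted operator kills all terms of \eqref{leading} except the \(i\)th, so the coefficient is zero.

Thus only monomials of weight less than \(u\) occur in the \(f_i\). There are \(O((\log k)^u)\) of these in degrees \(O(k)\).
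\end{proof}

A finite subscheme \(Z = Z_0 \sqcup Z_1 \sqcup \cdots\) of an integral projective variety is \emph{scattered} if the \(Z_i\) have bounded length, and \(Z_1, Z_2, \ldots\) are chosen successively as general members of irreducible families whose general member misses any given proper closed subset. No condition is placed on the position of \(Z_0\).

\begin{lm} \label{lm:scattered}
Let \(Z\) be scattered, with pieces of length at most \(u\), and let \(\oo(1)\) be very ample. Let \(W\) be a space of sections of a line bundle, one of which is nowhere zero on \(Z_0\). If \(\dim W > \operatorname{length} Z\), then \(Z\) imposes independent conditions on \(W \cdot H^0(\oo(u))\). Moreover, a divisor in any fixed linear system contains a bounded number of points of \(Z\).
\end{lm}
\begin{proof}
For \(i \geq 1\), choose a nonzero \(f_i \in W\) vanishing on \(Z_0, \ldots, Z_{i - 1}\). By generality \(f_i\) is nowhere zero on \(Z_i\), so \(f_i \cdot H^0(\oo(u))\) surjects onto the sections over \(Z_i\). For \(Z_0\), use the given section. For the second statement, the same reasoning shows that points taken from distinct \(Z_i\) with \(i \geq 1\) impose independent conditions on the linear system until it is empty.
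\end{proof}

\section{A Projected Scroll \label{sec:scroll}}

From now on \(X = \pp^s \times \pp^1\). Let \(A\) be the pullback of the hyperplane class of \(\pp^s\), and \(\Phi\) the class of a fiber over \(\pp^1\). A \emph{vertical line} is a line in such a fiber. For \(n \geq 3\), put \(H = A + n\Phi\), and let
\[\nu \colon X \to S \subset \pp^r\]
be defined by \(r + 1\) general sections of \(H\). This map is finite and embeds each fiber linearly. Put \(m = H^{s + 1} = (r - 1)n\). Distinct points of \(X\) with the same image are \emph{conjugate}. The conductor of \(\nu\) defines subschemes \(\Delta \subset S\) and \(\tD \subset X\).

\subsection{The Double Locus}
The following facts are classical in characteristic zero.

\begin{lm} \label{lm:double}
The map \(\nu\) is birational, and is unramified and at most two-to-one outside codimension \(2\). The schemes \(\Delta\) and \(\tD\) are integral of dimension \(s\), and \(S\) has two smooth transverse branches at a general point of \(\Delta\). A general vertical line meets \(\tD\) transversely in \(m - 2\) points, and \(\deg \Delta = (m - 1)(m - 2)/2\).
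\end{lm}
\begin{proof}
Conjugate points lie in different fibers. The class \(H\) is very ample, separates three points in different fibers, and separates the first-order neighborhoods of two such points. Dimension counts therefore give the first sentence and both transversality statements. They also show that the variety of conjugate pairs has pure dimension \(s\).

To see that this variety is irreducible, fix the first of the \(r + 1\) sections, \(f_0\). We may discard its zero locus, since a general hyperplane contains no component of the double locus. Send a pair \((x, y)\) in different fibers to the class of the functional \(f \mapsto (f/f_0)(x) - (f/f_0)(y)\) on \(H^0(H)\). By separation of first-order neighborhoods this map is unramified, so its image has dimension \(2r - 2 > r\). The conjugate pairs form the preimage of a general linear space of codimension \(r\), which is irreducible by Bertini's theorem \cite[\S6]{jou}.

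By duality, the conductor is \(\nu_* \oo(-\tD)\), with \(\tD \sim (m - r - 1)H - K_X\). In particular \(\Delta\) is Cohen--Macaulay; being generically reduced, it is integral. The two numbers follow from the class of \(\tD\).
\end{proof}

\subsection{Subsheaves}
Let \(\F \subset \nu^* E\) be a saturated subsheaf of rank \(j\), with \(0 < j < q\), and put
\[\xi(\F) = c_1(\F) - j\mu H.\]
We call \(\F\) \emph{compatible} if its fibers at a general pair of conjugate points agree. For real curve classes, write \(\gamma \leq \gamma'\) if \(\gamma' - \gamma\) is effective. The next proof extends a pencil from a divisor using an unstable rank \(2\) sheaf, following Lazarsfeld, Reider, and Paoletti \cite{paoletti}.

\begin{lm} \label{lm:extend}
If \(n\) is large in terms of \(E\), then \(\xi(\F) \cdot \gamma_0 \leq -s!\) for every compatible \(\F\) and every curve class \(\gamma_0\) with \(H^s/(5r) \leq \gamma_0 \leq H^s\).
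\end{lm}
\begin{proof}
In this proof, \(O\) and ``bounded'' refer to \(n \to \infty\), with constants depending only on \(E\). Suppose \(\xi(\F) \cdot \gamma_0 > -s!\). The coordinates of \(\det \F \to \nu^* \wedge^j E\) are sections \(g_0, g_1, \ldots\) of \(G = jcH - c_1(\F)\) with no common divisor. Effective divisors on \(X\) are nef, so
\[G \cdot H^s \leq 5r \cdot G \cdot \gamma_0 = O(m).\]

We claim that each \(g_i/g_0\) is the restriction of a ratio of forms of bounded degree on \(\pp^r\). We may assume \(G \neq 0\), and after a general change of coordinates, that \(g_0\) and \(g_i\) have no common divisor. Let \(\mathcal{A} = \oo_S g_0 + \oo_S g_i \subset \nu_* \oo(G)\), and let \(\mathcal{K}\) be the kernel of \(\oo_{\pp^r}^2 \to \mathcal{A}\). By compatibility, \(\mathcal{A}\) is invertible at a general point of \(\Delta\). It therefore restricts to a line bundle of degree \(G \cdot H^s\) on a general plane section of \(S\). So \(\mathcal{K}\) is reflexive of rank \(2\), with \(c_1 = -m\) and \(c_2 = G \cdot H^s = O(m)\).

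In any characteristic, a semistable reflexive sheaf of rank \(2\) on projective space has \(c_1^2 \leq 4c_2\) \cite[\S3]{hartshorne}. Thus \(\mathcal{K}\) has a saturated subsheaf \(\oo(-e)\) with \(0 \leq e < m/2\). Then \(c_2 \geq e(m - e)\), so \(e\) is bounded. The inclusion \(\oo(-e) \subset \mathcal{K}\) is a relation of degree \(e\) between \(g_0\) and \(g_i\), which proves the claim.

Hence \((g_0 : g_1 : \cdots)\) is the pullback of \((P_0 : P_1 : \cdots)\), for coprime forms \(P_i\) of a bounded degree \(e'\). The conditions that the vector \((P_i)\) lie in \(\wedge^j E\) and be decomposable are equations of bounded degree. They hold on \(S\), so they hold on \(\pp^r\) once \(m\) is large. We obtain a subsheaf of \(E\) of rank \(j\) and degree \(jc - e'\). By stability, \(jc - e' \leq j\mu - 1/q\).

Now \(G = e'H - B\), where \(B\) is the common divisor of the \(\nu^* P_i\). Two general combinations of the \(P_i\) define a complete intersection of degree \(e'^2\). Since \(\nu\) is unramified and at most two-to-one in codimension \(1\), we get \(B \cdot H^s \leq 2e'^2\). Therefore
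\[\xi(\F) \cdot \gamma_0 = (jc - e' - j\mu) H \cdot \gamma_0 + B \cdot \gamma_0 \leq -\frac{m}{5rq} + 2e'^2,\]
a contradiction for large \(n\).
\end{proof}

We now fix \(n\), divisible by \(q \cdot r!\) and sufficiently large in terms of \(E\), and we fix \(\nu\). Implied constants may depend on these choices.

\section{Curves on the Scroll \label{sec:curves}}

Let \(k\) be large, and put
\[\sigma = \sigma(k) = \frac{n k^s}{s!}, \qquad \theta = 1 - \frac{1}{4r}.\]

\subsection{Standard Curves}
We use two types of curves \(D \subset X\), of degree \(a = H \cdot D \leq \theta\sigma\).
\begin{itemize}
\item \emph{Type I}, for \(a \geq \sigma/2\). Take a general vertical line \(F\), a general point \(z \in F\), and a point \(y\) conjugate to a point of \(F \cap \tD\). Let \(R\) be the graph of a map \(\varphi \colon \pp^1 \to \pp^s\) of degree \(a - n - 1\), general subject to \(y, z \in R\). Set \(D = R \cup F\).
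\item \emph{Type II.} Let \(D\) be a union of \(a\) general vertical lines.
\end{itemize}
A \emph{standard curve} is a curve of either type, possibly together with one more general vertical line.

A map of large degree can be prescribed to first order at any few points. So dimension counts show that a standard curve is transverse to \(\tD\), and is embedded by \(\nu\), except that in Type~I the curves \(\nu(R)\) and \(\nu(F)\) acquire a second node, at \(\nu(y)\).

Since \(\operatorname{Aut} X\) is transitive on general pairs of points, \(R\) is a general graph. Its normal bundle \(\varphi^* T_{\pp^s}\) is therefore balanced, because every globally generated bundle of rank \(s\) on \(\pp^1\) is a quotient of \(\oo^{s + 1}\).

\begin{lm} \label{lm:crude}
Fix \(\theta' < 1\). Let \(\alpha\) be large and \(\beta = n\alpha + O(1)\). A standard curve \(D\) of degree at most \(\theta' \sigma(\alpha)\) has \(H^1(\I_D(\alpha A + \beta\Phi)) = 0\).
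\end{lm}
\begin{proof}
For \(s = 1\), the curve \(D\) is a divisor and this is clear. In general, put \(\lambda = \lfloor \beta/s! \rfloor\). We first show, for all \(\alpha, \beta \geq 0\), that \(\lambda\alpha^{s - 1}\) general vertical lines impose independent conditions. This is clear if \(s = 1\) or \(\alpha = 0\). Otherwise, specialize
\[x_\alpha = \lambda\big(\alpha^{s - 1} - (\alpha - 1)^{s - 1}\big) \leq \lambda(s - 1)\alpha^{s - 2}\]
of the lines into a divisor \(X' = \pp^{s - 1} \times \pp^1\). By induction on \(s\), they impose independent conditions on \(X'\). The other lines meet \(X'\) in general points, which impose independent conditions as well, because the total number of conditions is
\[\alpha x_\alpha + \lambda\alpha^{s - 1} \leq \lambda s \alpha^{s - 1} \leq h^0(X', \alpha A + \beta\Phi).\]
The residual scheme is handled by induction on \(\alpha\).

Next consider the graph of a general map of degree \(e \leq \lambda\alpha^{s - 1}\), with \(s \geq 2\). Put \(x = \min(x_\alpha, \lfloor e/2 \rfloor)\). The graph of a general map of degree \(e - x\) meets \(X'\) in \(e - x\) general points. Attach vertical lines in \(X'\) at \(x\) of them; the union is a limit of graphs of maps of degree \(e\). The count above thus reduces \((\alpha, e)\) to \((\alpha - 1, e - x)\).

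Initially \(\lambda\alpha^{s - 1} - e\) is at least a fixed positive multiple of \(\beta^s\). It is unchanged by steps with \(x = x_\alpha\). There are \(O(\log \beta)\) other steps before \(e \leq 1\), and each changes it by \(O(\beta^{s - 1})\). So it stays positive until \(e \leq 1\), when the vanishing is clear.

Finally, the at most two vertical lines accompanying \(R\) are removed by restricting to their fibers, which lowers \(\beta\) by at most \(2\).
\end{proof}

\subsection{Vanishing}
For the rest of this section, \(D\) is standard, and \(Z \subset X \smallsetminus (D \cup \tD)\) is reduced and scattered, with
\begin{equation} \label{room}
\# Z \leq \chi(\I_D(kH)) - \epsilon k^{s + 1}
\end{equation}
for a fixed \(\epsilon > 0\). Let \(\Sigma = \nu(D \cap \tD)\). The conductor gives an exact sequence
\begin{equation} \label{conductor}
0 \to \nu_* \big(\I_{D \cup Z}(-\tD)\big) \to \I_{\nu(D \cup Z)/S} \to \I_{\Sigma/\Delta} \to 0.
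\end{equation}
Put
\begin{align*}
V(D, Z) &= H^0(E \otimes \I_{\nu(D \cup Z)/S}(k)), & \gamma &= \tfrac{k^s}{s!} H^s - [D], \\
v_X &= h^0(\I_{D \cup Z}(kH - \tD)), & v_\Delta &= h^0(\I_{\Sigma/\Delta}(k)).
\end{align*}
The class \(H^s\) is that of a constant graph plus \(sn\) vertical lines. So Lemma~\ref{lm:extend} applies to \(\gamma_0 = s! \gamma/k^s\).

\begin{lm} \label{lm:vanishing}
There is an \(\epsilon' > 0\) for which the following hold when \(k\) is large.
\begin{enumerate}
\item For any fixed divisor class \(B\), and \((1 - \epsilon')k \leq i \leq k\), the sheaf \(\I_{D \cup Z}(iH + B)\) is globally generated and has no higher cohomology. In particular,
\[h^0(\I_{D \cup Z}(kH - \tD + B)) = v_X + B \cdot \gamma + O(k^{s - 1}).\]
\item For any fixed \(e\), the sheaf \(\I_{\Sigma/\Delta}(k + e)\) has no higher cohomology. Moreover \(v_\Delta \geq \frac{\deg \Delta}{9r} \cdot \frac{k^s}{s!}\).
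\item The sheaf \(E \otimes \I_{\nu(D \cup Z)/S}(k)\) has no higher cohomology, and
\[\dim V(D, Z) = q(v_X + v_\Delta + \mu H \cdot \gamma) + O(k^{s - 1}).\]
\end{enumerate}
\end{lm}
\begin{proof}
(1) For small \(\epsilon'\) and \((1 - 2\epsilon')k \leq i \leq k\), Lemma~\ref{lm:crude} gives \(H^1(\I_D(iH + B)) = 0\), and \eqref{room} gives \(h^0(\I_D(iH + B)) > \# Z\). The higher groups vanish since \(\oo_D(iH + B)\) is nonspecial. Castelnuovo--Mumford regularity gives global generation. Now add \(Z\) using Lemma~\ref{lm:scattered}, and apply regularity again. The formula is Riemann--Roch.

(2) Since \(n \leq m/2\) and \(m \geq 8r\),
\[D \cdot \tD \leq (m - 2)\theta\sigma + O(1) \leq \left(1 - \frac{1}{8r}\right) \deg \Delta \cdot \frac{k^s}{s!} + O(1).\]
This gives the bound on \(v_\Delta\). In Type~II, the set \(\Sigma\) is scattered in \(\Delta\), and Lemma~\ref{lm:scattered} gives the vanishing.

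In Type~I, specialize \(R\) to the union of a general graph \(R_0\) of large fixed degree through \(y\) and \(z\), and general vertical lines meeting \(R_0\). These lines form an \(s\)-dimensional family, and one of them passes through each point off \(R_0\). So a general one misses any given proper closed subset of \(\tD\). The limit of \(R \cap \tD\) thus maps isomorphically to a scattered subscheme of \(\Delta\). By Lemma~\ref{lm:scattered} and semicontinuity, \(\nu(R \cap \tD)\) imposes independent conditions in degree \(k + e\) for every fixed \(e\). The boundedly many other points of \(\Sigma\) raise the regularity by a bounded amount.

(3) Write \(E\) as a quotient of a fixed sum of line bundles, with kernel \(E'\). Tensoring either outer term of \eqref{conductor} with \(E'(k)\) gives a sheaf with no cohomology in degrees \(\geq 2\). So (1) and (2) give the vanishing, and Riemann--Roch gives the dimension.
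\end{proof}

\subsection{Sections of Subsheaves}

\begin{prop} \label{prop:sub}
If \(V' \subset V(D, Z)\) generates a subsheaf of rank \(j\), with \(0 < j < q\), then
\[\dim V' \leq \frac{j}{q} \dim V(D, Z) - \frac{k^s}{2}.\]
\end{prop}
\begin{proof}
Let \(\F \subset \nu^* E\) be the corresponding saturated subsheaf. Let \(j'\) be the dimension of the intersection of its fibers at general conjugate points. The restriction of \(V'\) to \(\Delta\) generates a sheaf of rank at most \(j'\). Choosing \(j'\) suitable coordinates embeds it in \(H^0(\I_{\Sigma/\Delta}(k + c))^{j'}\), so it has dimension at most \(j' v_\Delta + O(k^{s - 1})\).

It remains to count the sections in \(V'\) that vanish on \(\Delta\). Choose \(j\) coordinates for which \(\F \to \oo(cH)^j\) is injective, and filter \(\F\) by the vanishing of successive coordinates. In codimension \(1\), the graded pieces are \(\oo(cH - B_\alpha)\), for effective divisors \(B_\alpha\) with \(\sum B_\alpha \sim jcH - c_1(\F)\). Our sections are correspondingly filtered, with graded pieces
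\[W_\alpha \subset H^0(\mathcal{J}), \qquad \mathcal{J} = \I_{D \cup Z}(kH - \tD + cH).\]
The elements of \(W_\alpha\) vanish on \(B_\alpha\) as sections of \(\mathcal{J}\), which is invertible in codimension \(1\). We claim that for any fixed \(M\), uniformly in \(\F\),
\begin{equation} \label{piece}
\dim W_\alpha \leq v_X + cH \cdot \gamma - \min(B_\alpha \cdot \gamma, Mk^s) + o(k^s).
\end{equation}

Put \(i = \lfloor \epsilon' k \rfloor\). By Lemma~\ref{lm:vanishing}(1), some section \(f\) of \(\mathcal{J}(-iH)\) vanishes on no component of \(B_\alpha\). Considering \(f \cdot H^0(iH)\), we see that \(W_\alpha\) has codimension at least \(h^0(iH) - h^0(iH - B_\alpha)\) in \(H^0(\mathcal{J})\). This exceeds \(Mk^s\), proving \eqref{piece}, unless the class of \(B_\alpha\) lies in a finite set depending on \(M\).

In the latter case, divide by the equation of \(B_\alpha\). The resulting sections vanish on all but boundedly many points of \(Z\), by Lemma~\ref{lm:scattered}. If \(s = 1\), they still vanish on \(D\). If \(s \geq 2\), then by generality \(B_\alpha\) contains boundedly many lines of \(D\) and does not contain \(R\), so we lose \(O(k) = o(k^s)\) conditions. Now \eqref{piece} follows from Lemma~\ref{lm:vanishing}(1).

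Sum \eqref{piece} over \(\alpha\), with \(M\) large, and use Lemma~\ref{lm:vanishing}(3):
\[\dim V' - \frac{j}{q} \dim V(D, Z) \leq \max(\xi(\F) \cdot \gamma, -k^s) - (j - j') v_\Delta + o(k^s).\]
If \(j' = j\), then \(\F\) is compatible and \(\xi(\F) \cdot \gamma \leq -k^s\) by Lemma~\ref{lm:extend}. If \(j' < j\), we use
\[\xi(\F) \cdot \gamma \leq q(c - \mu) m \cdot \frac{k^s}{s!} \quad \text{and} \quad v_\Delta \geq \frac{(m - 1)(m - 2)}{18r} \cdot \frac{k^s}{s!},\]
together with the fact that \(m\) is large in terms of \(E\).
\end{proof}

\section{Maximal Rank on the Scroll \label{sec:trace}}

\begin{thm} \label{thm:trace}
Fix \(\epsilon > 0\) and a mobile family of clusters on \(X\). Let \(D\) be of Type~I or~II. Let \(Z^+ \subset X \smallsetminus (D \cup \tD)\) be the union of a reduced scattered set and at least \(\epsilon k^{s + 1}\) general clusters. For large \(k\), the sheaf \(E \otimes \I_{\nu(D \cup Z^+)/S}(k)\) satisfies \(h^0 \leq \max(\chi, 0)\), where \(\chi\) is its Euler characteristic.
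\end{thm}
\begin{proof}
Put \(V = V(D, \emptyset)\), so that \(\chi = \dim V - q \cdot \# Z^+\) and \(\dim V \geq q(1 - \theta)k\sigma - O(k^s)\). By adding general points or deleting points, and decreasing \(\epsilon\), we may assume \(|\chi| < q\).

We apply Proposition~\ref{prop:line} to \(\E = \nu^* E \otimes \I_D(kH)\), on the open set where it is locally free, with \(L\) a general vertical line. Choose a general \(\Gamma \subset L\) of size \(k + O(1)\), such that \(H^0(\E|_L(-\Gamma)) = 0\) and \(U^2 + q < h = O(1)\). Specialize \(\# \Gamma\) of the clusters so that their first points make up \(\Gamma\). Since \(p_1\) is smooth, these clusters can be moved so as to give \(\Gamma\) arbitrary velocities.

Let \(N\) be the number of remaining clusters, and let \(Z\) consist of all points not in \(\Gamma\) or in these \(N\) clusters. By mobility, \(Z\) is scattered. Since \(N \geq \epsilon k^{s + 1}/2\), the pair \((D \cup L, Z)\) satisfies \eqref{room} with a smaller \(\epsilon\). By Lemma~\ref{lm:vanishing}(3), the space \(V^0 = V(D \cup L, Z)\) has dimension
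\[\dim V - \chi(\E|_L) - q \cdot \# Z = UN + h + \chi.\]
Note that \(N_0 = N - O(1)\). It remains to check the two hypotheses.

\emph{Hypothesis (b).} Put \(i = \lfloor \epsilon' k \rfloor\). By Lemma~\ref{lm:vanishing}(1), the sheaf \(\nu^* E \otimes \I_{D \cup L \cup Z}((k - i)H - \tD)\) is globally generated. So, given \(\lambda \neq 0\), it has a section \(f\) with \(\lambda(df) \neq 0\). The subspace \(f \cdot H^0(iH) \subset V^0\) shows that \(V^\lambda\) has codimension greater than \(i\). This suffices, since \(\dim V^0 = UN_0 + O(1)\).

\emph{Hypothesis (a).} Let \(V' \subset V^0\) be nonzero with \(w(V') < U\), generating a subsheaf of rank \(j\). As before, filter \(V'\) using \(j\) coordinates. Its \(j\) graded pieces are subspaces of \(H^0(\I_{D \cup L \cup Z}((k + c)H))\), which has dimension \(uN + O(k^s)\) by Lemma~\ref{lm:vanishing}. Let \(e\) be the number of pieces of dimension at least \(k\).

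The first point of a general cluster imposes \(j\) conditions on \(V'\). After these are imposed, \(e\) pieces still have dimension at least \(k - q\). By mobility, Lemma~\ref{lm:scalar} applies to the other \(u - 1\) points with the first point held fixed. So they impose independent conditions on each of these pieces, and
\[w(V') \geq j + e(u - 1).\]
If \(e < j\), then \(w(V') \geq eu + 1\), while \(\dim V' \leq euN + O(k^s)\). If \(e = j\), then \(w(V') \geq ju\), so \(j < q\), and Proposition~\ref{prop:sub} gives \(\dim V' \leq juN - k^s/2 + O(1)\). In both cases \(\dim V' < N_0 \cdot w(V')\).
\end{proof}

The same argument on \(\pp^r\) provides the base of our induction.

\begin{lm} \label{lm:base}
Fix a curve \(C \subset \pp^r\). For large \(k\), let \(Y\) be the union of \(C\) and general points, such that \(\chi = \chi(E \otimes \I_Y(k))\) satisfies \(|\chi| < q\). Then \(h^0(E \otimes \I_Y(k)) \leq \max(\chi, 0)\).
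\end{lm}
\begin{proof}
Apply Proposition~\ref{prop:line} to \(V = H^0(E \otimes \I_C(k))\), with clusters of size one, \(Z = \emptyset\), and \(L\) a general line. Choose \(\Gamma\) as above. Serre vanishing gives the dimension of \(V^0\), and (b) follows as above. We have \(N_0 = \chi(E(k))/q - O(k)\).

For (a), let \(\F \subset E\) have rank \(j\), with \(0 < j < q\). Filtering by coordinates gives \(h^0(\F(k)) \leq \sum_{\alpha = 1}^j h^0(\oo(k + c - e_\alpha))\), where \(e_\alpha \geq 0\) and \(\sum e_\alpha = jc - \deg \F > j(c - \mu)\). Decrease the \(e_\alpha\) until their sum is \(\lfloor j(c - \mu) \rfloor + 1\). Then Riemann--Roch gives, uniformly in \(\F\),
\[h^0(\F(k)) \leq \frac{j}{q} \chi(E(k)) - \frac{k^{r - 1}}{q(r - 1)!} + O(k^{r - 2}) < jN_0. \qedhere\]
\end{proof}

\section{Reducible Brill--Noether Curves \label{sec:bn}}

A connected nondegenerate stable map \(f\) with \(H^1(f^* T_{\pp^r}) = 0\) is a smooth point of the moduli space and is a BN-curve. It follows that attaching a \(1\)-secant line to any BN-curve gives a BN-curve: such unions form an irreducible family, whose general member satisfies this vanishing. A rational normal curve has restricted tangent bundle \(\oo_{\pp^1}(r + 1)^r\) and normal bundle \(\oo_{\pp^1}(r + 2)^{r - 1}\), and a unique one passes through \(r + 3\) general points. The constructions below are variants of those in \cite{rbn}.

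\subsection{Bouquets}
Fix general points \(o_1, \ldots, o_{r + 2} \in \pp^r\). A \emph{bouquet} is a connected stable map obtained by gluing smooth nondegenerate curves \(G\) with \(H^1(T_{\pp^r}|_G) = 0\) at some of the \(o_i\). We insert a contracted rational component wherever more than two branches are glued. Vector fields on \(\pp^r\) take arbitrary values at the \(o_i\), so every bouquet has \(H^1(f^* T_{\pp^r}) = 0\). We use three kinds of \emph{petals}:
\[\begin{array}{c|c|c|c}
\text{kind} & \text{curve} & \text{glued at} & \text{change in } (d, g) \\\hline
1 & \text{rational normal curve} & o_1 & (r, 0) \\
2 & \text{rational normal curve} & \text{all } o_i & (r, r + 1) \\
3 & \text{BN-curve of degree } 3r \text{ and genus } 2r + 2 & \text{all } o_i & (3r, 3r + 3)
\end{array}\]
The last two kinds do not change \(\rho\). So every \((d, g)\) with \(\rho \geq 0\) is realized by a general BN-curve through the \(o_i\), of degree bounded in terms of \(r\) (the \emph{stem}), together with petals of kinds \(1\) and \(2\). The same holds with kinds \(1\) and \(3\).

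\begin{lm} \label{lm:mobile}
General petals of kind \(1\) meet \(S\) transversely, away from \(\Delta\), in a mobile family of clusters. The same holds for kind \(3\).
\end{lm}
\begin{proof}
A general translate of a smooth curve \(G\) is transverse to \(S\) and misses \(\Delta\). For mobility, it suffices that \(N_G\) have no \(H^1\) after twisting down by the gluing points and any three points of \(G \cap S\). This is clear for kind \(1\).

For kind \(3\), degenerate \(G\) to three petals of kind \(2\), and mark the \(o_i\) and one point on each petal. Vector fields move the \(o_i\) arbitrarily, and deformations of the separate petals move the other three points arbitrarily. So evaluation at \(r + 5\) general points of \(G\) is smooth. The required vanishing thus holds, with general gluing points, for triples in a dense open subset of \(G^3\). For any three distinct points of \(\pp^r\), the elements of \(\operatorname{PGL}_{r + 1}\) that carry all three into \(S\) have codimension at least \(3\). Hence a general translate of \(G\) has no bad triple on \(S\).
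\end{proof}

\subsection{Attaching a Rational Curve}
Fix a constant \(c_r\), sufficiently large in terms of \(r\).

\begin{lm} \label{lm:glue}
Suppose that \(r \mid a\), that \(1 \leq \ell \leq (r + 2)a/r + 1\), that \(d' \geq c_r(a + 1)\), and that \(\rho(d' + a, g' + \ell - 1) \geq 0\). Let \(C'\) be a smooth \(\ell\)-pointed BN-curve of degree \(d'\) and genus \(g'\), with \(H^1(T_{\pp^r}|_{C'}) = 0\), at which the evaluation map to \((\pp^r)^\ell\) is smooth. Then gluing any genus \(0\) stable map of degree \(a\) to \(C'\) at these \(\ell\) points gives a BN-curve.
\end{lm}
\begin{proof}
Let \(\mathcal{A}\) be the space of \(\ell\)-pointed BN-curves of degree \(d'\) and genus \(g'\), possibly nodal, at which \(H^1(f^* T_{\pp^r}) = 0\) and evaluation is smooth. Let \(\mathcal{B} = \overline{M}_{0, \ell}(\pp^r, a)\). Both are irreducible. Chains of \(a/r\) rational normal curves show that \(\mathcal{B}\) dominates \((\pp^r)^\ell\).

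The generic fiber of \(\mathcal{A} \to (\pp^r)^\ell\) is smooth and irreducible. It has a rational point: take a bouquet with petals of kinds \(1\) and \(2\), whose \(i\)th petal is the rational normal curve through \(o_1, \ldots, o_{r + 2}\) and the \(i\)th point. So this fiber is geometrically irreducible, and \(\mathcal{A} \times_{(\pp^r)^\ell} \mathcal{B}\) is irreducible. It suffices to find one point of it for which the glued curve has \(H^1(f^* T_{\pp^r}) = 0\).

Put \(e = \max(0, \ell - 1 - (r + 1)a/r) \leq a/r\). Our hypotheses give \(\rho(d', g') \geq re\). Write \(e = (r + 1)t - i\) with \(0 \leq i \leq r\), and let \(i' = \min(i, g')\). Then \(\rho(d' - rt, g' - i') \geq 0\): it equals \(\rho(d', g') - re\) if \(i' = i\), and otherwise the genus is zero and the degree is large. Take a bouquet \(C_0\) with these invariants and with petals of kinds \(1\) and \(2\). Mark one point on each of \(\ell - e\) petals.

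Add \(t\) further rational normal curves, each glued at \(o_1\) and carrying \(r + 1\) marked points, except that the last is glued at \(o_1, \ldots, o_{1 + i'}\) and carries \(r + 1 - i\) marked points. This gives a point of \(\mathcal{A}\), whose marked points may be taken general.

Pass a chain of \(a/r\) rational normal curves through the marked points. Distribute those of \(C_0\) with at most \(r + 2\) on the first link and at most \(r + 1\) on each later link, and put the other \(e\) on different links. The glued curve is built from \(C_0\) by adding the links in order, and then the \(t\) further curves. Each is a rational normal curve attached at no more than \(r + 2\) points, so the vanishing of \(H^1(f^* T_{\pp^r})\) is preserved.
\end{proof}

\section{The Degeneration Argument \label{sec:deg}}

We allow negative genus. Call \((d, g)\) \emph{admissible} if \(g \geq 0\) and \(\rho(d, g) \geq 0\), or if \(g < 0\) and \(d + g \geq r\). In the first case, let \(C(d, g)\) be a general BN-curve. In the second, let it be the disjoint union of \(-g\) general lines and a general rational curve of degree \(d + g\). The \emph{main component} is the one that is not a line. Let \(Y\) be the union of \(C(d, g)\) and \(b\) general points, and put \(P(k) = \chi(E(k))\) and
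\begin{align*}
h(k, d, g, b) &= h^0(E \otimes \I_Y(k)), \\
\chi(k, d, g, b) &= \chi(E \otimes \I_Y(k)) = P(k) - q\big((k + \mu)d + 1 - g + b\big).
\end{align*}

\subsection{The Inductive Step}

\begin{prop} \label{prop:step}
Let \(k\) be large, let \((d, g)\) and \((d', g')\) be admissible, and let \(b, b' \geq 0\). Suppose \(a = d - d'\) is a positive multiple of \(r\) with \(a \leq \theta\sigma\), and that one of the following holds:
\begin{enumerate}
\item[(I)] \(a \geq \sigma/2\), \(0 \leq g - g' \leq \frac{r}{r - 1} a\), and \(b' = b + 1\). Put \(x = 0\).
\item[(II)] \(g \leq g' \leq \min(0, g + a)\), and \(x := b - b' \geq 0\).
\end{enumerate}
Suppose also that the degree \(d''\) of the main component of \(C(d', g')\) satisfies \(d'' \geq c_r(a + 1)\) and \(d'' + x \geq k^{r - 1}/(4 \cdot r!)\). Write \(\chi = \chi(k, d, g, b)\) and \(\chi' = \chi(k - m, d', g', b')\). Then
\[h(k, d, g, b) \leq h(k - m, d', g', b') + \max(\chi - \chi', 0).\]
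\end{prop}
\begin{proof}
We attach \(\nu(D)\) to \(C' = C(d', g')\), where \(D\) has degree \(a\) and the corresponding type.
\begin{itemize}
\item In case (I), the curve \(\nu(R)\) meets the main component in \(\max(g, 0) - \max(g', 0) + 1\) points, and meets \(\min(g, 0) - \min(g', 0)\) of the lines once each.
\item In case (II), exactly \(a - (g' - g)\) lines of \(\nu(D)\) meet the main component, once each.
\end{itemize}
We also put \(x\) of the \(b\) points at general points of \(S\).

\emph{The trace.} First degenerate the main component to a bouquet with petals of kinds \(1\) and \(3\). Make the attachments on distinct petals, at general points of the relevant components of \(D\). By Lemma~\ref{lm:mobile}, the points of \(C' \cap S\) off \(\nu(D)\) form a scattered set, with the stem contributing \(Z_0\). The unattached petals of the two kinds, and the \(x\) points, give general clusters from three mobile families. By our bound on \(d'' + x\), one family contributes at least a fixed multiple of \(k^{s + 1}\) clusters. So Theorem~\ref{thm:trace} applies to the union \(Y_S\) of \(\nu(D)\), \(C' \cap S\), and the \(x\) points.

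Now deform \(C'\) to a general curve. The points of \(C' \cap S\) move, and \(D\) can follow the points of attachment. This is clear for lines. For \(R\) we keep \(y\) and \(z\) fixed, and use that its normal bundle is balanced of slope \(\frac{r - 1}{r - 2} a - O(1)\), while there are at most \(\frac{r}{r - 1} a + 1\) attachments. By semicontinuity, the conclusion of Theorem~\ref{thm:trace} holds for a general \(C'\) and a suitable \(D\). Also, evaluation at the points of attachment on the main component is smooth, since this holds for the bouquet.

\emph{The degeneration.} In case (II), the curve \(C_0 = C' \cup \nu(D)\) is a limit of \(C(d, g)\).

In case (I), we identify \(z\) with \(\nu(z)\). Let \(F_t\) be the line through \(\nu(y)\) and a point \(z_t\) which leaves \(z\) transversely to \(S\). For general \(t\), the curve \(\nu(R) \cup F_t\) has genus \(0\) and degree \(a\). Lemma~\ref{lm:glue} applies to its union with the main component; if \(g' < 0\), the condition on \(\rho\) follows from \(d'' \geq c_r(a + 1)\). Adding the \(1\)-secant lines, we see that \(C_t = C' \cup \nu(R) \cup F_t\) is a limit of \(C(d, g)\).

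The flat limit \(C_0\) of the \(C_t\) is \(C' \cup \nu(D)\) with an embedded point of length one at \(z\). A local equation \(f\) of \(S\) is not in its ideal. Indeed, if \(f + tf_1\) vanished on the family, then restricting to \(\nu(R)\) would give \(f_1(z) = 0\), and evaluating at \(z_t\) would contradict transversality. So the embedded point does not change the trace on \(S\), and contributes the reduced point \(z\) to the residual scheme.

\emph{Conclusion.} In both cases, let \(Y_0\) be the union of \(C_0\) and the \(b\) points. Its trace on \(S\) is \(Y_S\), and its residual \(Y'\) is the union of \(C'\) and \(b'\) points. We have the exact sequence
\[0 \to E \otimes \I_{Y'}(k - m) \to E \otimes \I_{Y_0}(k) \to E \otimes \I_{Y_S/S}(k) \to 0,\]
whose last term has \(h^0 \leq \max(\chi - \chi', 0)\). This bound persists if we translate \(S\) and \(Y_0\) by a general element of \(\operatorname{PGL}_{r + 1}\). Since \(C'\) is general with \(z\) fixed, the translate of \(Y'\) is general. The result follows by semicontinuity.
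\end{proof}

\subsection{Trading the Curve for Points}

\begin{prop} \label{prop:critical}
Let \(k_0\) be large, let \(g_0 \geq 0\) and \(\rho(d_0, g_0) \geq 0\), and suppose \(|\chi(k_0, d_0, g_0, 0)| \leq q k_0^{r - 1}\). Then \(h(k_0, d_0, g_0, 0) \leq \max(\chi(k_0, d_0, g_0, 0), 0)\).
\end{prop}
\begin{proof}
Let \(\chi_*\) be the remainder of \(\chi(k_0, d_0, g_0, 0)\) modulo \(q\), taken with \(|\chi_*| < q\) and with the same sign unless it is zero. We apply Proposition~\ref{prop:step} repeatedly, always with \(rq \mid a\) and \(\chi' = \chi_*\). It suffices to reach a curve of bounded degree while keeping \(k\) large, since then Lemma~\ref{lm:base} applies.

At each stage write \(d = \delta k^{r - 1}/r!\). Since \(q \cdot r!\) divides \(m\), the number \(Q = (P(k) - P(k - m))/q\) is an integer. The condition \(\chi' = \chi_*\) is the following equation in integers:
\begin{equation} \label{count}
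(k - m + \mu)a - (g - g') + (b - b') = Q - md - \frac{\chi - \chi_*}{q}.
\end{equation}
Here \(Q - md = (1 - \delta/r)k\sigma + O(k^s)\), and the last term vanishes after the first step.

\emph{First phase: \(\delta \geq 1/2\).} We maintain \(g \geq -3\sigma\). Since \(b \geq 0\), the formula for \(\chi\) gives \(\delta \leq 1 + o(1)\); initially \(\delta = 1 + o(1)\). If \(g - g'\) and \(b - b'\) are \(O(k^s)\), then \eqref{count} gives
\[a = a_0 + O(k^{s - 1}), \qquad a_0 = \left(1 - \frac{\delta}{r}\right)\sigma - \frac{\chi - \chi_*}{qk}.\]
The last term is at most \(k^s = s!\,\sigma/n\) in absolute value. As \(n\) is large, it follows that \(\sigma/2 \leq a \leq \theta\sigma\).

Changing \(a\) by \(rq\) changes the left side of \eqref{count} by at most \(rqk\). So, given \(b'\), we can solve \eqref{count} with \(g - g'\) in any prescribed interval of length \(rqk\) whose endpoints are \(O(k^s)\). This length is at most \(rq \cdot s!\,\sigma/n\), a small fraction of \(\sigma\). Fix \(\kappa\) midway between \(\frac{r + 1}{r}\) and \(\frac{r}{r - 1}\). We can therefore proceed as follows.
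\begin{itemize}
\item If \(g > -\sigma/2\), use (I) with \(\kappa a \leq g - g' \leq \frac{r}{r - 1} a\).
\item If \(g \leq -\sigma/2\), use (II) with \(b' = b\) and \(\sigma/4 \leq g' - g \leq \sigma/2\).
\end{itemize}
Both preserve \(g \geq -3\sigma\), and both preserve \(g \leq 0\) once it holds. If \(g' \geq 0\), then \(\rho(d', g') > \rho(d, g)\) because \(\kappa > \frac{r + 1}{r}\). Moreover \(d'' = d - O(k^s)\). So \((d', g')\) is admissible, and all hypotheses of Proposition~\ref{prop:step} hold.

Only boundedly many consecutive steps use (II). Hence \(k_0 - k = O(b + 1)\). The formula for \(\chi\) gives \(b = O(k^r)\), so \(k\) stays above a fixed multiple of \(k_0^{1/r}\). The phase therefore ends at a large level \(k_1\), with \(\delta = 1/2 - o(1)\).

At that point \(b \sim k_1^r/(2 \cdot r!)\), while \(b \leq k_0\). So \(k_1 = O(k_0^{1/r})\) and \(d = o(d_0)\). It follows that \(g \leq 0\). Otherwise every step used (I), and \(g \leq g_0 - \kappa(d_0 - d) < 0\) since \(g_0 \leq \frac{r + 1}{r} d_0\).

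\emph{Second phase.} As long as \(d \geq 6c_r \cdot rq\), let \(a\) be the largest multiple of \(rq\) with
\[a \leq \min\left(\left(1 - \frac{1}{r}\right)\sigma, \frac{d}{3c_r}\right).\]
Put \(g' = \min(0, g + a)\), and define \(b'\) by \eqref{count}. After boundedly many steps \(g = 0\).

A step in which the first term gives the minimum changes \(k^{r - 1}/r! - d\) by \(O(k^{s - 1})\). Any other step changes it by \(O(k^s)\), and multiplies \(d\) by at most \(1 - 1/(6c_r)\), so there are \(O(\log k_1)\) of these. Thus, throughout this phase,
\[\frac{k^{r - 1}}{r!} - d = \left(\frac{1}{2} + o(1)\right)\frac{k_1^{r - 1}}{r!}.\]
In particular \(k \geq k_1/2\) and \(\delta \leq 1/2 + o(1)\). The formula for \(\chi'\) then gives \(b' > 0\), and \eqref{count} gives
\[b - b' \geq \frac{1 - \delta}{r} k\sigma - O(k^s) \geq \frac{k^{r - 1}}{4 \cdot r!}.\]
Finally \(d'' \geq c_r(a + 1)\): if \(g' < 0\) then \(d''\) is of order \(k^{r - 1}\), and if \(g' = 0\) this follows from \(a \leq d/(3c_r)\). So case (II) applies at every step, and we end with \(g = 0\), \(d\) bounded, and \(k \geq k_1/2\).
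\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Since \(g \leq \frac{r + 1}{r} d\), we may assume \(d\) is large. Let \(k\) be the largest integer with \(\chi(k, d, g, 0) \leq 0\). Then \(k = (r!\, d)^{1/(r - 1)} + O(1)\), and
\[\chi(k + 1, d, g, 0) - \chi(k, d, g, 0) = q\left(\frac{k^{r - 1}}{(r - 1)!} - d\right) + O(k^{r - 2}) \leq qk^{r - 1}.\]
So Proposition~\ref{prop:critical} applies to both \(k\) and \(k + 1\).

The first application gives \(H^0(E \otimes \I_C(k)) = 0\), so \eqref{res} is injective in all degrees at most \(k\). For \(j \geq k - r\), the bundle \(E(j)|_C\) is a quotient of a sum of line bundles of degree greater than \(2g - 2\), so \(E \otimes \I_C(j)\) has no cohomology in degrees \(\geq 2\). The second application therefore gives \(H^1(E \otimes \I_C(k + 1)) = 0\). Thus \(E \otimes \I_C\) is \((k + 2)\)-regular, and \eqref{res} is surjective in all degrees greater than \(k\). \qed

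\section{Syzygies and Unstable Bundles \label{sec:res}}

\subsection{Proof of Theorem~\ref{thm:res}}
The bundles \(\Omega^i\) are stable in every characteristic; we recall why. Exterior powers of the standard representation of \(\operatorname{GL}_r\) are irreducible, so \(\Omega^i\) has no proper nonzero \(\operatorname{PGL}_{r + 1}\)-invariant subsheaf. Applying this to the Harder--Narasimhan filtration, and then to the socle, shows that \(\Omega^i\) is a direct sum of stable bundles. As \(\Omega^i\) is simple, it is stable.

Let \(d\) be large enough for Theorem~\ref{thm:main} to apply to \(\Omega^0, \ldots, \Omega^r\). Then the ideal \(I\) of \(C\) has \(I_{k - 1} = 0\), and \(H^1(\I_C(k)) = 0\), and \(I\) is \((k + 1)\)-regular. So \(\mathsf{F}_i\) is generated in degrees \(k + i\) and \(k + i + 1\). The Koszul complex breaks up into the sequences
\[0 \to \Omega^i(i) \to \wedge^i \mathsf{S}_1 \otimes \oo \to \Omega^{i - 1}(i) \to 0.\]
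These identify the numbers of generators in the two degrees with
\[h^0(\Omega^i \otimes \I_C(k + i)) \quad \text{and} \quad h^1(\Omega^{i + 1} \otimes \I_C(k + i + 1))\]
respectively. By Bott's formula and Riemann--Roch, \(\chi(\Omega^i \otimes \I_C(k + i)) = \chi_i\). This sheaf has no cohomology in degrees \(\geq 2\), and by Theorem~\ref{thm:main} one of \(h^0\) and \(h^1\) vanishes. \qed

\subsection{The Necessity of Semistability}

\begin{prop} \label{prop:converse}
If \(E\) is not slope-semistable, then the conclusion of Theorem~\ref{thm:main} fails for general rational curves of infinitely many degrees.
\end{prop}
\begin{proof}
Let \(\F \subset E\) be saturated, of slope \(\mu' > \mu\). Given a large \(k\), let \(d\) be minimal with \(\chi(k, d, 0, 0) \leq 0\). Then \(\chi(k, d, 0, 0) = O(k)\) and \(d \sim k^{r - 1}/r!\), and maximal rank would force \eqref{res} to be injective. A general \(C\) misses the locus where \(\F\) is not locally free, and
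\[\frac{h^0(\F(k)) - h^0(\F(k)|_C)}{\operatorname{rk} \F} = (\mu' - \mu)\left(\frac{k^{r - 1}}{(r - 1)!} - d\right) + O(k^{r - 2}) > 0.\]
So \eqref{res} is not injective.
\end{proof}

\end{document}
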